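# Optimal Approximation of Linear Threshold Functions

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine how many variables, and how large integer weights, are needed to approximate a linear threshold function $f$ on $\{-1,1\}^n$ to error $\epsilon$.

Our first result is that $f$ is $\epsilon$-close to a threshold function of at most $\mathrm{Inf}(f)^2/(2\epsilon^2)$ variables, where $\mathrm{Inf}(f)$ is the total influence. This is optimal up to a constant factor. It sharpens the $\mathrm{Inf}(f)^2\cdot\mathrm{poly}(1/\epsilon)$ bound of Diakonikolas and Servedio [DS09].

Our second result is that $f$ is $\epsilon$-close to a threshold function with integer weights at most $\sqrt n\cdot(1/\epsilon)^{\frac12\log\log(1/\epsilon)+O(1)}$. We prove a lower bound that matches this up to a $\mathrm{poly}(1/\epsilon)$ factor. The bound in [DS09] was $n^{3/2}\cdot2^{\tilde O(1/\epsilon^{2/3})}$, and the best previous bound, due to De, Diakonikolas, Feldman and Servedio [DDFS14], was $\sqrt n\cdot(1/\epsilon)^{O(\log^2(1/\epsilon))}$. The main ingredient is a new inverse Littlewood–Offord theorem. It also yields a robust version of Chow's theorem with the optimal leading exponent, and a faster algorithm for the Chow parameters problem.

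## 1 Introduction

A *threshold function* is a Boolean function $f(x)=\mathrm{sign}(w\cdot x-\theta)$ on $\{-1,1\}^n$, with real weights $w_i$ and a real threshold $\theta$; we take $\mathrm{sign}(0)=1$. These functions are basic objects in learning theory, circuit complexity and the theory of voting. Their exact representations are well understood. Integer weights of size $2^{O(n\log n)}$ always suffice [MTT61], and weights of size $n^{n/2}2^{-O(n)}$ are sometimes necessary [Hås94, AV97].

Much simpler representations exist once a small error is allowed. We call $g$ an *$\epsilon$-approximator* for $f$ if $\Pr[f(x)\ne g(x)]\le\epsilon$, where $x$ is uniform unless we say otherwise. Diakonikolas and Servedio [DS09] studied two measures of the simplicity of an approximator: its number of variables and the size of its integer weights. We give matching upper and lower bounds for both. Throughout, $\log$ is to base 2, and asymptotic notation hides only absolute constants.

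### 1.1 First main result: the optimal junta size.

Let $\mathrm{Inf}_i(f)$ be the probability that flipping $x_i$ changes $f(x)$, and let $\mathrm{Inf}(f)=\sum_i\mathrm{Inf}_i(f)$. Friedgut [Fri98] showed that any Boolean function has an $\epsilon$-approximator on $2^{O(\mathrm{Inf}(f)/\epsilon)}$ variables. For threshold functions, [DS09] reduced this to $\mathrm{Inf}(f)^2\cdot\mathrm{poly}(1/\epsilon)$, with a polynomial of large degree, and gave a lower bound of $\Omega(\mathrm{Inf}(f)^2+1/\epsilon^2)$. A related theorem, under a hypothesis on noise sensitivity, appears in [DJS+12]. We show that the right answer is the product of the two terms in the lower bound.

**Theorem 1** (First Main Theorem). *For every $\epsilon>0$, every threshold function $f$ is $\epsilon$-approximated by a threshold function that depends on at most $\mathrm{Inf}(f)^2/(2\epsilon^2)$ variables.*

Proposition 8 shows that this is tight up to a constant factor.

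**Techniques.** We delete the variables of small influence and leave the other weights unchanged. To bound the error, we correlate $f$ with the deleted part of its own linear form. Correlating a threshold function with its linear form goes back to Chow [Cho61], and combining this with Khintchine's inequality goes back to Gotsman and Linial [GL94].

### 1.2 Second main result: the optimal integer weights.

Servedio [Ser07] proved that integer weights of size $\sqrt n\cdot2^{\tilde O(1/\epsilon^2)}$ suffice for $\epsilon$-approximation. The second main theorem of [DS09] gave $n^{3/2}\cdot2^{\tilde O(1/\epsilon^{2/3})}$. Building on work of Goldberg [Gol06], De, Diakonikolas, Feldman and Servedio [DDFS14] obtained
$$\sqrt n\cdot(1/\epsilon)^{O(\log^2(1/\epsilon))},$$
which to our knowledge has remained the best upper bound. The known lower bound is $\max\{\Omega(\sqrt n),(1/\epsilon)^{\Omega(\log\log(1/\epsilon))}\}$ [Hås94, Gol06, Ser07]. We close this gap and identify the leading constant in the exponent.

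**Theorem 2** (Second Main Theorem).

1. *For $0<\epsilon\le1/2$, every $n$-variable threshold function $f$ is $\epsilon$-approximated by a threshold function whose weights $v_1,\dots,v_n$ are integers satisfying*
$$\Big(\sum_i v_i^2\Big)^{1/2}\le \mathrm{Inf}(f)\cdot(1/\epsilon)^{\frac12\log\log(1/\epsilon)+O(1)}\le\sqrt n\cdot(1/\epsilon)^{\frac12\log\log(1/\epsilon)+O(1)}.$$
2. *For $0<\epsilon\le1/64$ and $n\ge\log(1/\epsilon)$, there is an $n$-variable threshold function such that every $\epsilon$-approximating threshold function with integer weights has a weight of magnitude at least $\sqrt n\cdot(1/\epsilon)^{\frac12\log\log(1/\epsilon)-O(1)}$.*

So, up to a $\mathrm{poly}(1/\epsilon)$ factor, the cost of approximation is $\sqrt n$ times the cost of exactly representing a threshold function of $\log(1/\epsilon)$ variables.

**Techniques.** Our overall plan comes from [DS09]: find a linear form for $f$ that is rarely close to zero, and round it. There, anti-concentration is obtained by making the weights well separated and applying a theorem of Halász [Hal77]. We instead describe the weight vectors for which anti-concentration fails.

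Suppose that $w\cdot x$ falls in an interval of length 2 with probability at least $2^{-k}$. We show that $w$ is then close to the row space of an integer matrix with $r\le k$ rows, and that the distance times the determinant of the row lattice is at most $2^{O(k)}k^{(k-r)/2}$ (Theorem 9). The large part of $w$ thus has only $r$ degrees of freedom. We choose these afresh by a linear programming argument in the manner of [MTT61], which costs a factor $2^{O(k)}k^{r/2}$. The rank cancels in the product, leaving $2^{O(k)}k^{k/2}$.

Statements like Theorem 9 are called *inverse Littlewood–Offord theorems*; see Tao and Vu [TV09], Rudelson and Vershynin [RV08], and Nguyen and Vu [NV11]. Our application needs sharp dependence on $k$ and control of every coordinate. The proof borrows Fourier level sets from [Hal77], averaging over a level set from [NV11], and dissociated sets from [TV09]. Its main new steps are a reduction to $2k$ rescaled coordinates and a count of approximate integer relations among them.

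**Discussion.** The same argument gives one approximator that works under all $\tilde O(1/\epsilon^2)$-wise independent distributions. It also improves the robust Chow theorem of [DDFS14] from $\epsilon^{O(\log^2(1/\epsilon))}$ to $\epsilon^{(1/2+o(1))\log\log(1/\epsilon)}$, where the constant $1/2$ is optimal.

**Organization.** Sections 2 and 3 prove the two main theorems. Section 4 treats limited independence and Chow parameters, and Section 5 lists open questions.

## 2 Theorem 1: The optimal junta size

After some preliminaries, we bound the error caused by deleting a set of variables (Section 2.2), deduce Theorem 1 (Section 2.3), and show that it is tight (Section 2.4).

### 2.1 Preliminaries.

#### 2.1.1 Notation and Fourier coefficients.

We write $\|\cdot\|$ for the Euclidean norm and $w_S$ for the restriction of $w$ to a set $S$ of coordinates. For a matrix $V$, its $i$-th column is $V_i$, and $V_S$ is the submatrix of columns in $S$. Empty determinants equal 1.

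For an affine function $\ell(x)=\ell_0+\sum_i\ell_ix_i$ we put $\|\ell\|^2=\sum_{i=0}^n\ell_i^2=\mathbf E[\ell^2]$. We write $\hat f(0)=\mathbf E[f]$ and $\hat f(i)=\mathbf E[f(x)x_i]$. A threshold function is monotone or antimonotone in each variable, so $\mathrm{Inf}_i(f)=|\hat f(i)|$. By Parseval's identity and Cauchy–Schwarz, $\mathrm{Inf}(f)\le\sqrt n$.

#### 2.1.2 Probabilistic facts.

**Fact 3** (Khintchine's inequality [Sza76]). *For every $c\in\mathbb R^n$, $\mathbf E|c\cdot x|\ge\|c\|/\sqrt2$.*

**Fact 4.** *For every $c\neq0$, $\Pr[c\cdot x>\|c\|/2]\ge3/32$.*

Fact 4 follows from symmetry and the Paley–Zygmund inequality applied to $(c\cdot x)^2$, since $\mathbf E(c\cdot x)^4\le3\|c\|^4$.

A distribution on $\{-1,1\}^n$ is *$K$-wise independent* if every set of at most $K$ coordinates is uniformly distributed.

**Fact 5.** *Let $q\ge1$ be an integer, and let $x$ be $2q$-wise independent. If $\Pi$ is an orthogonal projection of rank at most $q$, then $\Pr[\|\Pi x\|>6\sqrt q]\le2^{-q-1}$. In particular, $\Pr[|c\cdot x|>6\sqrt q\|c\|]\le2^{-q-1}$ for every $c$.*

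*Proof.* Let $x$ first be uniform, and let $\gamma$ be a standard Gaussian vector. Then
$$\mathbf E_x\exp(\|\Pi x\|^2/4)=\mathbf E_\gamma\mathbf E_x\exp(\Pi\gamma\cdot x/\sqrt2)\le\mathbf E_\gamma\exp(\|\Pi\gamma\|^2/4)\le2^{q/2}.$$
Hence $\mathbf E\|\Pi x\|^{2q}\le(4q)^q2^{q/2}$. This is the expectation of a polynomial of degree $2q$, so the bound holds for every $2q$-wise independent $x$. Markov's inequality bounds the probability in question by $(\sqrt2/9)^q\le2^{-q-1}$. □

### 2.2 Deleting variables from a threshold function.

O'Donnell and Servedio [OS08] showed that a threshold function is $O(\epsilon)$-close to a junta on its high-influence variables unless the remaining influences have Euclidean norm $\Omega(\epsilon^2)$; see [DS09, Theorem 11]. The next lemma gives a linear relation between these two quantities, for any set of variables.

**Lemma 6.** *Let $f(x)=\mathrm{sign}(w\cdot x-\theta)$, let $H$ and $T$ partition $[n]$, and let $f_H(x)=\mathrm{sign}(w_H\cdot x_H-\theta)$. Then*
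$$\Pr[f\ne f_H]\le\Big(\frac12\sum_{i\in T}\mathrm{Inf}_i(f)^2\Big)^{1/2}.$$

*Proof.* We may assume that $w_T\ne0$, and rescale so that $\|w_T\|=1$. Put $S=w_T\cdot x_T$. Fix $x_H$, and let $\lambda=w_H\cdot x_H-\theta$. The event $E$ that $f\ne f_H$ is $\{S<-\lambda\}$ if $\lambda\ge0$, and $\{S\ge-\lambda\}$ if $\lambda<0$.

In both cases $E$ is a tail of the symmetric variable $S$ that excludes zero. So, if $E$ is nonempty, Fact 3 gives
$$\mathbf E\big[|S|\,\big|\,E\big]\ge\mathbf E[S\mid S>0]\ge\mathbf E|S|\ge1/\sqrt2.$$
Since $f_H$ is constant once $x_H$ is fixed, and $\mathbf E[S]=0$,
$$\mathbf E_{x_T}[fS]=\mathbf E_{x_T}[(f-f_H)S]=2\,\mathbf E_{x_T}\big[|S|\mathbf 1_E\big]\ge\sqrt2\,\Pr_{x_T}[E].$$
Averaging over $x_H$ gives $\sqrt2\Pr[f\ne f_H]\le\sum_{i\in T}w_i\hat f(i)$, and Cauchy–Schwarz finishes the proof. □

### 2.3 Proof of Theorem 1.

We may assume that $\mathrm{Inf}(f)>0$. Let $\tau=2\epsilon^2/\mathrm{Inf}(f)$ and $H=\{i:\mathrm{Inf}_i(f)>\tau\}$. Then $|H|\le\mathrm{Inf}(f)/\tau=\mathrm{Inf}(f)^2/(2\epsilon^2)$. Also $\sum_{i\notin H}\mathrm{Inf}_i(f)^2\le\tau\,\mathrm{Inf}(f)=2\epsilon^2$. By Lemma 6, $f_H$ is an $\epsilon$-approximator for $f$. □

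### 2.4 Discussion: a matching lower bound.

Let $\mathrm{Maj}_b(z)=\mathrm{sign}(z_1+\dots+z_b)$. We use the following standard fact.

**Fact 7.** *Every $(1/16)$-approximator $g$ for $\mathrm{Maj}_b$ depends on at least $b/2$ variables.*

*Proof.* By Fact 3, $\widehat{\mathrm{Maj}_b}(i)=\mathbf E|z_1+\dots+z_b|/b\ge(2b)^{-1/2}$ for each $i\in[b]$. If $g$ ignores $t$ variables, then Parseval's identity gives $t/(2b)\le\mathbf E(\mathrm{Maj}_b-g)^2\le1/4$. □

The next example is that of [DS09, Proposition 14] with a larger majority.

**Proposition 8.** *For all $M\ge2$ and $0<\epsilon\le1/32$, there is a threshold function $f$ with $\mathrm{Inf}(f)\le M$ all of whose $\epsilon$-approximators depend on $\Omega(M^2/\epsilon^2)$ variables.*

*Proof.* Take $a=\lfloor\log(1/(16\epsilon))\rfloor$ and $b=\lfloor(M/(64\epsilon))^2\rfloor$. Let $f(x,z)=\mathrm{sign}\big(b\sum_{i=1}^a(x_i-1)+\sum_{j=1}^bz_j\big)$. This equals $\mathrm{Maj}_b(z)$ when $x=(1,\dots,1)$, and equals $-1$ otherwise. Therefore
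$$\mathrm{Inf}(f)\le a2^{1-a}+2^{-a}\sqrt b\le1+M/2\le M.$$
On the subcube $x=(1,\dots,1)$, an $\epsilon$-approximator has error at most $2^a\epsilon\le1/16$. Now apply Fact 7. □

## 3 Theorem 2: The optimal integer weights

The upper bound is proved in three steps.

1. Show that a weight vector with poor anti-concentration is close to a rational subspace of low dimension and small determinant.
2. Change the component in that subspace to get an affine function of small norm that separates most inputs with margin 1.
3. Round its coefficients.

Section 3.1 states the result of the first step. Sections 3.2 and 3.3 carry out the other two steps, and Section 3.4 proves the first. The lower bound is in Section 3.5.

### 3.1 An inverse theorem for anti-concentration.

For $w\in\mathbb R^n$, let
$$p(w)=\max_{v\in\mathbb R}\Pr[|w\cdot x-v|\le1].$$
Conditioning on the variables outside a set $S$ shows that
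$$p(w_S)\ge p(w).\tag{1}$$

**Theorem 9.** *Let $k\ge1$ be an integer, and suppose that $p(w)\ge2^{-k}$. Then there are an integer $0\le r\le k$, a matrix $A\in\mathbb Z^{r\times n}$ of rank $r$, and vectors $a\in\mathbb R^r$ and $\zeta\in\mathbb R^n$ such that $w=A^{\mathsf T}a+\zeta$ and*
$$\det(AA^{\mathsf T})^{1/2}\,(1+\|\zeta\|)\le2^{O(k)}\,k^{(k-r)/2}.$$

The bound does not depend on $n$ or on the size of $w$. The size of $a$ is not controlled, and our next task is to replace it.

### 3.2 From the inverse theorem to a large margin.

Fix a decomposition $w=A^{\mathsf T}a+\zeta$, where $A$ is an integer $r\times n$ matrix of rank $r$, and fix an integer $q\ge\max\{r,1\}$. Let $D=\det(AA^{\mathsf T})^{1/2}\ge1$, and let $\Pi$ be the orthogonal projection onto the row space of $A$. Call $x\in\{-1,1\}^n$ *typical* if
$$\|\Pi x\|\le6\sqrt q\qquad\text{and}\qquad|\zeta\cdot x|\le6\sqrt q\,\|\zeta\|.$$
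By Fact 5, $x$ is typical with probability at least $1-2^{-q}$.

**Lemma 10.** *Let $f(x)=\mathrm{sign}(w\cdot x-\theta)$. There is an affine function $\ell$ with*
$$\|\ell\|\le(r+2)(7\sqrt q)^{r+1}D\,(1+\|\zeta\|)$$
*such that $f(x)\ell(x)\ge\min\{1,|w\cdot x-\theta|\}$ for every typical $x$.*

*Proof.* Put $\tau=1+6\sqrt q\|\zeta\|$ and $\varphi(y)=a\cdot y-\theta$. We consider a linear program in $(b,b_0)\in\mathbb R^r\times\mathbb R$. For each $y=Ax$ with $x$ typical, it has the constraint
$$\begin{aligned}
b\cdot y+b_0&=\varphi(y)&&\text{if }|\varphi(y)|\le\tau,\\
b\cdot y+b_0&\ge\tau&&\text{if }\varphi(y)>\tau,\\
b\cdot y+b_0&\le-\tau&&\text{if }\varphi(y)<-\tau.
\end{aligned}$$
The program is feasible, since $(a,-\theta)$ is a solution.

For any solution, $\ell(x)=b\cdot Ax+b_0+\zeta\cdot x$ has the required margin. Indeed, let $x$ be typical. If $|\varphi(Ax)|\le\tau$, then $\ell(x)=w\cdot x-\theta$. If $\varphi(Ax)>\tau$, then both $\ell(x)$ and $w\cdot x-\theta$ are at least $\tau-|\zeta\cdot x|\ge1$. The third case is symmetric.

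It remains to find a small solution. A minimal face of a nonempty polyhedron is the full solution set of some of its constraints, taken as equalities [Sch86, Chapter 8]. So there is a system of equations $b\cdot y_j+b_0=c_j$, with linearly independent vectors $(y_j,1)$ and with $|c_j|\le\tau$, all of whose solutions are feasible. Complete these vectors to a basis of $\mathbb R^{r+1}$ using some of the vectors $(A_i,0)$ and $(0,1)$, and give the added equations right-hand side zero. The resulting system has a nonsingular integer matrix $Q$, and its unique solution $(b,b_0)$ is feasible.

Let $S=(AA^{\mathsf T})^{1/2}$ and $\xi=(Sb,b_0)$. In terms of $\xi$, the system has matrix $Q'=Q\cdot\mathrm{diag}(S^{-1},1)$, and $|\det Q'|\ge1/D$. We have $\|S^{-1}Au\|=\|\Pi u\|$ for all $u\in\mathbb R^n$. Therefore every row of $Q'$ has norm at most $\sqrt{36q+1}\le7\sqrt q$.

The norm of the $j$-th column of $Q'^{-1}$ is the $r$-dimensional volume spanned by the rows of $Q'$ other than the $j$-th, divided by $|\det Q'|$. By Hadamard's inequality this is at most $D(7\sqrt q)^r$. Hence $\|\xi\|\le(r+1)\tau D(7\sqrt q)^r$.

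Finally, $\|A^{\mathsf T}b\|=\|Sb\|$, so $\|\ell\|\le\|\xi\|+\|\zeta\|$. The claimed bound follows from $\|\zeta\|\le\tau\le7\sqrt q(1+\|\zeta\|)$. □

**Theorem 11.** *For every threshold function $f$ and all integers $q\ge k\ge1$, there is an affine function $\ell$ such that*
$$\|\ell\|\le2^{O(k)}q^{(k+1)/2},\qquad\Pr[f\ell<1]\le2^{-k}+2^{-q},\qquad\Pr[f\ell\le0]\le2^{-q}.$$

*Proof.* Choose a representation of $f$ in which $w\cdot x\ne\theta$ for all $x$. Let $\rho>0$ be the least number with $\Pr[|w\cdot x-\theta|\le\rho]\ge2^{-k}$, and rescale so that $\rho=1$. Then
$$p(w)\ge2^{-k}\qquad\text{and}\qquad\Pr[|w\cdot x-\theta|<1]<2^{-k}.\tag{2}$$
Apply Theorem 9 and then Lemma 10. This gives
$$\|\ell\|\le2^{O(k)}q^{(r+1)/2}k^{(k-r)/2}\le2^{O(k)}q^{(k+1)/2}.$$
On typical inputs $f\ell>0$, and $f\ell\ge1$ unless $|w\cdot x-\theta|<1$. □

### 3.3 Proof of Theorem 2: the upper bound.

The rounding is as in [Ser07] and [DS09, Lemma 22]. Apply Theorem 11 with $q=k=\lceil\log(1/\epsilon)\rceil+2$, and set $\alpha=1/(6\sqrt{kn})$. For $0\le i\le n$, let $v_i$ be an integer nearest to $\ell_i/\alpha$. Let $g(x)=\mathrm{sign}(v_0+\sum_{i\ge1}v_ix_i)$.

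The rounding errors $\delta_i=\ell_i-\alpha v_i$ satisfy $|\delta_0|<1/2$ and $\|(\delta_1,\dots,\delta_n)\|\le\alpha\sqrt n/2$. By Fact 5, $|\sum_{i\ge1}\delta_ix_i|\le1/2$ except with probability $2^{-k-1}$. When this inequality holds and $f(x)\ell(x)\ge1$, we have $g(x)=f(x)$. Thus
$$\Pr[f\ne g]\le2\cdot2^{-k}+2^{-k-1}\le5\epsilon/8.\tag{3}$$
An integer nearest to $y$ has magnitude at most $2|y|$, so
$$\Big(\sum_{i=0}^nv_i^2\Big)^{1/2}\le\frac{2\|\ell\|}{\alpha}\le\sqrt n\cdot2^{O(k)}k^{k/2}\le\sqrt n\cdot(1/\epsilon)^{\frac12\log\log(1/\epsilon)+O(1)}.\tag{4}$$

To replace $\sqrt n$ by $\mathrm{Inf}(f)$, first use Theorem 1 to approximate $f$ to error $\epsilon/2$ by a threshold function of $n'\le2\,\mathrm{Inf}(f)^2/\epsilon^2$ variables. If $n'=0$, all weights may be taken to be zero. Otherwise apply (3) and (4) to this function, with error parameter $\epsilon/2$. These changes are absorbed by the $O(1)$ in the exponent. This proves part 1 of Theorem 2, given Theorem 9. □

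### 3.4 Proof of Theorem 9.

Fix $w$ and $k$ with $p(w)\ge2^{-k}$. We first assign a length $L_i$ to each coordinate. Informally, $L_i$ is the size of the multiples of $w_i$ that can be used without destroying concentration. We then select at most $2k$ coordinates which, once scaled by their lengths, can stand in for all $n$. Finally we count approximate integer relations among the selected weights.

#### 3.4.1 Assigning lengths to the coordinates.

Given positive numbers $L_1,\dots,L_n$ and a set $I\subseteq[n]$, define a Euclidean norm on $\mathbb R^I$ by
$$N(z)^2=\sum_{i\in I}\frac{z_i^2}{L_i^2}+(w_I\cdot z)^2.$$
Put $R=4\sqrt k$, and call $z\in\mathbb Z^I$ *short* if $N(z)\le R$.

**Lemma 12.** *There are real numbers $L_1,\dots,L_n\ge1$ such that:*

*(a) $\sum_iL_i^{-2}\le k+3$;*

*(b) $L_i\min\{|w_i|,1\}\le2^{k+7}$ for every $i$;*

*(c) for every $I$ with $|I|\le2k$, there are at least $\frac12e^{-13k}\prod_{i\in I}L_i$ short vectors in $\mathbb Z^I$.*

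*Proof.* Write $\|y\|_{\mathbb T}$ for the distance from $y$ to $\mathbb Z$. We start with the usual argument of Esseen [Ess66] and Halász [Hal77]. The function
$$F(y)=\int_{-1}^1(1-|t|)\cos(2\pi ty)\,dt=\Big(\frac{\sin\pi y}{\pi y}\Big)^2$$
is nonnegative, and is at least $4/\pi^2$ for $|y|\le1/2$. Take its expectation at $y=(w\cdot x-v)/2$, where $v$ attains $p(w)$. Using $|\cos\pi y|\le\exp(-2\|y\|_{\mathbb T}^2)$, we get
$$2^{-k}\le\frac{\pi^2}{2}\int_0^1\prod_i|\cos(\pi tw_i)|\,dt\le5\int_0^1\exp\Big(-2\sum_i\|tw_i\|_{\mathbb T}^2\Big)dt.$$
It follows that the set $G=\{t\in[0,1]:\sum_i\|tw_i\|_{\mathbb T}^2\le k+2\}$ has measure
$$|G|\ge2^{-k}/5-e^{-2k-4}\ge2^{-k-3}.$$
Let $\mu_i$ be the average of $\|tw_i\|_{\mathbb T}^2$ over $G$, and define $L_i$ by $L_i^{-2}=\mu_i+1/(2n)$. Since $\mu_i\le1/4$, we have $L_i\ge1$. Since $\sum_i\mu_i\le k+2$, part (a) holds.

For (b), assume $w_i\ne0$ and let $\eta=|G|/8$. The set of $t\in[0,1]$ with $\|tw_i\|_{\mathbb T}\le\eta\min\{|w_i|,1\}$ has measure at most
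$$2\eta\min\{|w_i|,1\}\cdot\frac{\lceil|w_i|\rceil}{|w_i|}\le4\eta=|G|/2.$$
Hence $\mu_i\ge\frac12\eta^2\min\{w_i^2,1\}$, and $L_i\min\{|w_i|,1\}\le\sqrt2/\eta\le2^{k+7}$.

For (c), we estimate a Gaussian sum, as in [Ban93]. The function $e^{-\pi y^2}$ is its own Fourier transform. Apply this to the factor $e^{-\pi(w_I\cdot z)^2}$, and then use Poisson summation in each coordinate:
$$\begin{aligned}
\sum_{z\in\mathbb Z^I}e^{-\pi N(z)^2}
&=\int_{\mathbb R}e^{-\pi t^2}\prod_{i\in I}\Big(L_i\sum_{j\in\mathbb Z}e^{-\pi L_i^2(j-tw_i)^2}\Big)dt\\
&\ge e^{-\pi}\prod_{i\in I}L_i\cdot\int_G\exp\Big(-\pi\sum_{i\in I}L_i^2\|tw_i\|_{\mathbb T}^2\Big)dt.
\end{aligned}$$
We have $L_i^2\mu_i\le1$ and $|I|\le2k$. So Jensen's inequality bounds the last integral from below by $|G|e^{-2\pi k}$, and the whole sum is at least $e^{-13k}\prod_{i\in I}L_i$.

The vectors that are not short contribute at most
$$e^{-\pi R^2/2}\prod_{i\in I}\sum_{j\in\mathbb Z}e^{-\pi j^2/(2L_i^2)}\le e^{-8\pi k}\prod_{i\in I}(1+\sqrt2L_i)\le\tfrac12e^{-13k}\prod_{i\in I}L_i.$$
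Each short vector contributes at most 1, which proves (c). □

We fix these lengths from now on. For a set $I$ that is clear from context, $L$ denotes the diagonal matrix with entries $(L_i)_{i\in I}$.

#### 3.4.2 Reducing to $2k$ coordinates.

**Lemma 13.** *There are sets $J\subseteq I\subseteq[n]$ with $|J|\le k$ and $|I|\le2k$, and a matrix $V\in\{-1,0,1\}^{J\times n}$ with $V_J$ the identity, such that:*

*(a) the vector $\zeta^0=w-V^{\mathsf T}w_J$ satisfies $|\zeta^0_i|\le\min\{|w_i|,1\}$ for every $i$;*

*(b) with $\kappa=e^{3k+3}$, every real matrix $M$ with columns indexed by $J$ satisfies*
$$\det(MVV^{\mathsf T}M^{\mathsf T})\le\kappa\det(MV_IL^2V_I^{\mathsf T}M^{\mathsf T}).$$

*Proof.* Part (a) is an approximate form of the "zeroth inverse theorem" of [TV09]. Call $J$ *dissociated* if $|c\cdot w_J|>1$ for every nonzero $c\in\{-1,0,1\}^J$, and take a maximal dissociated set $J$. The values of $w_J\cdot x_J$ on distinct inputs are more than 2 apart. So $p(w_J)=2^{-|J|}$, and (1) gives $|J|\le k$.

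For $i\in J$, let $V_i$ be the corresponding unit vector. For $i\notin J$ with $|w_i|\le1$, let $V_i=0$. For every other $i$, maximality provides $V_i\in\{-1,0,1\}^J$ with $|w_i-V_i\cdot w_J|\le1$. This proves (a).

For (b), choose a set $B\subseteq[n]$ of size $|J|$ that maximizes
$$\Delta=|\det V_B|\prod_{i\in B}L_i,$$
and let $I=J\cup B$. Put $\Sigma=V_IL^2V_I^{\mathsf T}$ and $\Gamma=VV^{\mathsf T}+\Sigma$. By the Cauchy–Binet formula, $\det\Sigma\ge\Delta^2>0$. The same formula and Lemma 12(a) give
$$\begin{aligned}
\det\Gamma&=\sum_{|S|=|J|}(\det V_S)^2\prod_{i\in S}\big(1+\mathbf 1_{i\in I}L_i^2\big)\\
&\le\Delta^2\sum_{|S|=|J|}\prod_{i\in S}\big(L_i^{-2}+\mathbf 1_{i\in I}\big)
\le\Delta^2\exp\Big(\sum_iL_i^{-2}+|I|\Big)\le\kappa\det\Sigma.
\end{aligned}$$
Diagonalize the two forms simultaneously, as $\Sigma=CC^{\mathsf T}$ and $\Gamma=C\,\mathrm{diag}(\lambda_j)\,C^{\mathsf T}$. Each $\lambda_j$ is at least 1 because $\Gamma\succeq\Sigma$, and $\prod_j\lambda_j\le\kappa$. So the product of any subset of the $\lambda_j$ is at most $\kappa$. Cauchy–Binet, applied to $MC$, now gives $\det(M\Gamma M^{\mathsf T})\le\kappa\det(M\Sigma M^{\mathsf T})$. Since $VV^{\mathsf T}\preceq\Gamma$, part (b) follows. □

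#### 3.4.3 Counting approximate relations.

The next lemma is where the constant $1/2$ in Theorem 2 is determined. We build many approximate relations one binary digit at a time, a device familiar from the study of sums of dilates [Buk08]. A lattice containing so many small vectors must have small determinant.

**Lemma 14.** *Let $|I|\le2k$. There are an integer $0\le r\le k$, an integer matrix $P$ with $r$ linearly independent rows and with columns indexed by $I$, and a decomposition $w_I=P^{\mathsf T}a+\psi$, such that $Pz=0$ for every short $z\in\mathbb Z^I$ and*
$$\det(PL^2P^{\mathsf T})\,(1+\|L\psi\|^2)\le2^{O(k)}k^{k-r}.$$

*Proof.* Let $m=|I|$, and let $U\subseteq\mathbb R^I$ be the span of the short vectors. Put $d=\dim U$, $r=m-d$ and $\Lambda=U\cap\mathbb Z^I$. Let $\det_N\Lambda$ be the covolume of $\Lambda$ in the Euclidean space $(U,N)$.

**The rank.** By (1), there are at least $2^{m-k}$ points $y\in\{0,1\}^I$ for which $w_I\cdot y$ lies in a common interval of length 1. Subtract one of them, $y^*$, from all of them, and call the resulting set $Y$. Each $y\in Y$ has $N(y)^2\le m+1\le R^2$, so $Y\subseteq\Lambda$. Some $d$ coordinates determine a point of $U$, so $U$ contains at most $2^d$ points of $\{0,1\}^I-y^*$. (This is Odlyzko's observation [Odl88].) Hence $d\ge m-k$, that is, $r\le k$.

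**Many points of $\Lambda$.** Let $s=2^h$ be the power of two with $\sqrt k\le s<2\sqrt k$. Consider the vectors
$$\sum_{j=0}^{h-1}2^jy^{(j)}+sz,\qquad y^{(0)},\dots,y^{(h-1)}\in Y,\quad z\text{ short}.$$
They lie in $\Lambda$ and have $N$-norm at most $2sR$. They are also distinct. To see this, add $(s-1)y^*$ and reduce each coordinate modulo $s$; the binary digits then reveal every $y^{(j)}+y^*$, and hence also $z$. By Lemma 12(c), the number of these vectors is at least
$$s^{m-k}\cdot\tfrac12e^{-13k}\prod_{i\in I}L_i.\tag{5}$$

**Packing.** The space $U$ has a basis of short vectors. Given a point of $U$, round its $d$ coefficients in this basis to adjacent integers, independently and without bias. The expected squared $N$-distance moved is at most $dR^2/4\le(sR)^2$. So every point of $U$ is within distance $sR$ of $\Lambda$, and the Voronoi cell of $\Lambda$ lies in the ball of radius $sR$.

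The Voronoi cells around the vectors counted in (5) have disjoint interiors and lie in the ball of radius $3sR$. In any dimension, a Euclidean ball of radius $\rho$ has volume at most $e^{\pi\rho^2}$, because $e^{-\pi\|u\|^2}$ has integral 1. So our ball has volume at most $s^de^{9\pi R^2}=s^{m-r}2^{O(k)}$. Comparing with (5) gives
$$\det\nolimits_N\Lambda\cdot\prod_{i\in I}L_i\le2^{O(k)}s^{k-r}\le2^{O(k)}k^{(k-r)/2}.\tag{6}$$

**Duality.** Let the columns of $Z$ be a basis of $\Lambda$. Since $\Lambda$ contains all integer points of its span, $Z$ extends to a unimodular matrix $W=[Z\mid Z']$. Let $P$ consist of the last $r$ rows of $W^{-1}$. Then $P$ is an integer matrix of rank $r$ with kernel $U$.

Put $X=Z^{\mathsf T}L^{-2}Z$. Jacobi's identity for complementary minors, applied to $W^{\mathsf T}L^{-2}W$ and its inverse, gives
$$\det X\cdot\prod_{i\in I}L_i^2=\det(PL^2P^{\mathsf T}).$$
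Now let $c=Z^{\mathsf T}w_I$ and $\psi=L^{-2}ZX^{-1}c$. Then $Z^{\mathsf T}(w_I-\psi)=0$, so $w_I-\psi=P^{\mathsf T}a$ for some $a\in\mathbb R^r$. Moreover $\|L\psi\|^2=c^{\mathsf T}X^{-1}c$. The Gram matrix of the columns of $Z$ in the norm $N$ is $X+cc^{\mathsf T}$, so
$$(\det\nolimits_N\Lambda)^2=\det(X+cc^{\mathsf T})=\det X\cdot(1+\|L\psi\|^2).$$
The lemma follows by substituting these identities into the square of (6). □

#### 3.4.4 Completing the proof.

Take $J,I,V,\zeta^0$ from Lemma 13. Lemmas 12(b) and 13(a) give $L_i|\zeta^0_i|\le2^{k+7}$ for all $i$. Together with Lemma 12(a) and $|I|\le2k$, this yields
$$\|\zeta^0\|\le2^{O(k)}\qquad\text{and}\qquad\|L\zeta^0_I\|\le2^{O(k)}.\tag{7}$$
If $J$ is empty, then $w=\zeta^0$ and the theorem holds with $r=0$. Otherwise take $r,P,a,\psi$ from Lemma 14, and define
$$A=P_JV,\qquad\zeta=w-A^{\mathsf T}a.$$

For $i\in I\setminus J$, let $u\in\mathbb Z^I$ equal 1 in coordinate $i$, equal $-V_i$ on $J$, and vanish elsewhere. Then $w_I\cdot u=\zeta^0_i$, so $N(u)^2\le k+2$ and $u$ is short. Thus $Pu=0$, which says that $P_i=P_JV_i$. The same equation is immediate for $i\in J$. Hence
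$$A_I=P_JV_I=P.$$
In particular, $A$ is an integer matrix of rank $r$, and $\zeta_I=\psi$. Lemma 13(b) with $M=P_J$ gives
$$\det(AA^{\mathsf T})\le\kappa\det(PL^2P^{\mathsf T}).\tag{8}$$

It remains to bound $\zeta$. Since $\psi_J=w_J-P_J^{\mathsf T}a$, we have $\zeta=\zeta^0+V^{\mathsf T}\psi_J$. Restricting this to $I$ gives $V_I^{\mathsf T}\psi_J=\psi-\zeta^0_I$. Lemma 13(b), with the one-row matrix $M=\psi_J^{\mathsf T}$, therefore gives
$$\|V^{\mathsf T}\psi_J\|\le\sqrt\kappa\,\|L(\psi-\zeta^0_I)\|.$$
By (7), we conclude that $1+\|\zeta\|\le2^{O(k)}(1+\|L\psi\|^2)^{1/2}$. Combining this with (8) and Lemma 14 proves Theorem 9. □

### 3.5 Proof of Theorem 2: the lower bound.

We use the lower bound for exact representations. Håstad proved it when $k$ is a power of two, and Alon and Vu extended it to all $k$.

**Theorem 15** ([Hås94, AV97]). *For every $k\ge1$ there is a threshold function $F_k$ of $k$ variables such that every representation of $F_k$ with integer weights has a weight of magnitude at least $k^{k/2}2^{-O(k)}$.*

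**Corollary 16.** *If $\ell$ is affine and $F_k(x)\ell(x)\ge1$ for all $x$, then $\max_{1\le i\le k}|\ell_i|\ge k^{k/2}2^{-O(k)}$.*

*Proof.* Rounding the weights of $k\ell$ to nearest integers changes each value by at most $k/2$. The result still represents $F_k$, and its weights have magnitude at most $2k|\ell_i|$. □

We now combine $F_k$ with a majority in such a way that the two lower bounds multiply. Let $k=\lfloor\log(1/\epsilon)\rfloor-5\ge1$ and $b=n-k-1$. Since $n\ge k+2$, we have $b\ge n/(k+2)$. Write $F_k=\mathrm{sign}(h)$, where $h$ is affine and nonzero on the cube, and fix a point $x^*\in\{-1,1\}^k$. For $x\in\{-1,1\}^k$, $y\in\{-1,1\}$ and $z\in\{-1,1\}^b$, define
$$f(x,y,z)=\mathrm{sign}\Big(h(x)-\frac{1-y}{2}\,h(x^*)+\eta\sum_{j=1}^bz_j\Big),$$
where $0<\eta<\min_x|h(x)|/b$. Then $f(x,1,z)=F_k(x)$ and $f(x^*,-1,z)=\mathrm{Maj}_b(z)$.

Let $g=\mathrm{sign}(u\cdot x+u'y+c\cdot z-\theta)$ be an $\epsilon$-approximator with integer weights. For each fixed $(x,y)$, its error over $z$ is at most $2^{k+1}\epsilon\le1/16$.

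Taking $(x,y)=(x^*,-1)$, Fact 7 shows that $c$ has at least $b/2$ nonzero entries. Hence $\|c\|\ge\sqrt{b/2}$. Taking $y=1$, we claim that
$$F_k(x)\,(u\cdot x+u'-\theta)\ge\|c\|/2\qquad\text{for every }x.$$
If this failed for some $x$, Fact 4 would make the error over $z$ at least $3/32>1/16$. Corollary 16 now gives
$$\max_i|u_i|\ge\frac{\|c\|}{2}\,k^{k/2}2^{-O(k)}\ge\sqrt n\cdot(1/\epsilon)^{\frac12\log\log(1/\epsilon)-O(1)}.$$
This completes the proof of Theorem 2. □

## 4 Extensions to other distributions and to Chow parameters

The linear form constructed in Section 3.2 has two further uses. Its guarantees survive under limited independence (Section 4.1), and it certifies that the Chow parameters determine $f$ robustly (Section 4.2). Section 4.3 shows that the latter bound is nearly tight.

### 4.1 $K$-wise independent distributions.

As in [DS09], we transfer anti-concentration using the following theorem.

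**Theorem 17** ([DGJ+10]). *For every threshold function $h$ and every $K$-wise independent distribution with $K\ge2$, the probability that $h(x)=1$ is within $O(\log K/\sqrt K)$ of its value under the uniform distribution.*

**Theorem 18.** *For $0<\epsilon\le1/2$ there is $K=O(\epsilon^{-2}\log^2(1/\epsilon))$ with the following property. For every $n$-variable threshold function $f$, there is a threshold function $g$ with integer weights at most $\sqrt n\cdot(1/\epsilon)^{\frac12\log\log(1/\epsilon)+O(1)}$ such that $\Pr[f\ne g]\le\epsilon$ under every $K$-wise independent distribution.*

*Proof.* Take the function $g$ of (3) and (4). It can disagree with $f$ only if $x$ is not typical, or $|\sum_{i\ge1}\delta_ix_i|>1/2$, or $|w\cdot x-\theta|<1$, where $w$ and $\theta$ are as in (2). The first two events were bounded using Fact 5, which applies whenever $K\ge2k$. The third event is the complement of a union of two disjoint halfspaces. By Theorem 17, its probability is at most $2^{-k}+O(\log K/\sqrt K)$. The total error is at most $5\epsilon/8+O(\log K/\sqrt K)$, which is at most $\epsilon$ for a suitable $K$. □

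### 4.2 A robust version of Chow's theorem.

The *Chow parameters* of $f$ are $\hat f(0),\hat f(1),\dots,\hat f(n)$. Let $d_{\mathrm{Chow}}(f,g)$ be the Euclidean distance between the Chow parameters of $f$ and those of $g$. Chow [Cho61] showed that a threshold function is determined by these numbers.

Quantitative versions were proved in [Gol06, Ser07, OS08, DDFS14], and [DK19] extended robustness to higher degree. For a threshold function $f$ and a bounded function $g$ with $\mathbf E|f-g|\ge\epsilon$, the best previous bound is $d_{\mathrm{Chow}}(f,g)\ge\epsilon^{O(\log^2(1/\epsilon))}$ [DDFS14].

**Theorem 19.** *Let $f$ be a threshold function, let $g:\{-1,1\}^n\to[-1,1]$, and let $0<\epsilon\le1/4$. If $\mathbf E|f-g|\ge\epsilon$, then*
$$d_{\mathrm{Chow}}(f,g)\ge\epsilon^{\frac12\log\log(1/\epsilon)+\frac12\log\log\log(1/\epsilon)+O(1)}.$$

*Proof.* Apply Theorem 11 with $k=\lceil\log(1/\epsilon)\rceil+4$ and $q=\lceil Ck\log k\rceil$. For a large enough absolute constant $C$,
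$$\|\ell\|\le2^{O(k)}(k\log k)^{k/2}\qquad\text{and}\qquad\|\ell\|\,2^{-q/2}\le\epsilon/8.$$
Since $f-g=f\cdot|f-g|$ and $|f-g|\le2$, we have
$$\begin{aligned}
\mathbf E[(f-g)\ell]&\ge\mathbf E\big[|f-g|\,\mathbf 1_{f\ell\ge1}\big]-2\,\mathbf E\big[|\ell|\,\mathbf 1_{f\ell<0}\big]\\
&\ge\epsilon-2(2^{-k}+2^{-q})-2\|\ell\|2^{-q/2}\ \ge\ \epsilon/2.
\end{aligned}$$
The second line uses Cauchy–Schwarz. On the other hand, $\mathbf E[(f-g)\ell]\le\|\ell\|\,d_{\mathrm{Chow}}(f,g)$. Hence $d_{\mathrm{Chow}}(f,g)\ge\epsilon/(2\|\ell\|)$, which is the stated bound. □

The algorithm `ChowReconstruct` of [DDFS14] takes $\eta,\delta>0$ and a vector within Euclidean distance $\eta$ of the Chow parameters of a Boolean function $f$. It runs in time $\tilde O(n^2\eta^{-4}\log(1/\delta))$. With probability at least $1-\delta$, it outputs an affine function whose truncation $g$ to $[-1,1]$ satisfies $d_{\mathrm{Chow}}(f,g)\le6\eta$.

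Take $6\eta$ smaller than the bound in Theorem 19. Then $\Pr[f\ne\mathrm{sign}(g)]\le\mathbf E|f-g|<\epsilon$, and we obtain the following.

**Corollary 20.** *Let $0<\epsilon\le1/4$. Given the Chow parameters of a threshold function $f$ to Euclidean accuracy $\epsilon^{O(\log\log(1/\epsilon))}$, one can find, with probability at least $1-\delta$, a threshold function that $\epsilon$-approximates $f$ in time $\tilde O(n^2)\cdot(1/\epsilon)^{O(\log\log(1/\epsilon))}\cdot\log(1/\delta)$.*

In [DDFS14] the exponent in both the accuracy and the running time was $O(\log^2(1/\epsilon))$.

### 4.3 Discussion: the leading constant in Theorem 19 is optimal.

It was shown in [DDFS14] that the exponent in Theorem 19 must be $\Omega(\log\log(1/\epsilon))$. A duality argument recovers the constant.

**Proposition 21.** *For $0<\epsilon\le1/2$ there are a threshold function $f$ and a function $g$ with values in $[-1,1]$ such that $\mathbf E|f-g|\ge\epsilon$ and $d_{\mathrm{Chow}}(f,g)\le\epsilon^{\frac12\log\log(1/\epsilon)-O(1)}$.*

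*Proof.* Let $k=\lfloor\log(1/\epsilon)\rfloor$ and $f=F_k$. Let $u=\sum_x\phi(x)f(x)(1,x)$ be the point nearest the origin in the convex hull of the vectors $f(x)(1,x)$, where $\phi$ is a probability vector. Since $f$ is a threshold function, $u\ne0$.

The affine function $\ell$ with coefficient vector $u/\|u\|^2$ satisfies $f\ell\ge1$ everywhere. So Corollary 16 gives $\|u\|\le k^{-k/2}2^{O(k)}$. Now take $g=(1-\phi)f$. Then $\mathbf E|f-g|=2^{-k}\ge\epsilon$ and $d_{\mathrm{Chow}}(f,g)=2^{-k}\|u\|$. □

## 5 Conclusions and Future Work

Under the uniform distribution, the worst-case junta size for threshold functions is now known up to a constant factor, and the worst-case integer weight up to a $\mathrm{poly}(1/\epsilon)$ factor. We have not tried to optimize the latter factor.

Three questions remain. First, can the $\log\log\log(1/\epsilon)$ term in Theorem 19 be removed? It arises only because that proof needs $q$ to be larger than $k$. Second, what is the optimal weight under biased product distributions? These are treated in [DS09] but not here. Third, is there an analogue of Theorem 9 for polynomials of degree $d\ge2$? The bounds of [DK19] for polynomial threshold functions are of Ackermann type, and such an analogue might reduce them substantially.
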